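\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Dc}{D_{\mathbb C}^2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Capa}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{The Sharp Isocapacitary Inequality and Symmetrization for Complex Hessian Equations in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that balls minimize the complex \(k\)-Hessian capacity among all compact subsets of \(\C^n\) of given volume, provided that \(k\ge2\) and \(n\ge5k+2\). This gives a P\'olya--Szeg\H{o} principle for \(k\)-subharmonic functions, a Talenti comparison theorem, and the optimal volume bound for the sublevel sets of the Green function. No convexity or symmetry is assumed. Since real reflections do not preserve the operator, we obtain radial symmetry from the second variation of the Hessian energy. The dimensions \(k<n<5k+2\) are left open.
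\end{abstract}

\section{Introduction}

Let \(K\subset\C^n\) be compact, let \(1\le k<n\), and put \(\beta=(n-k)/k\). Consider the exterior problem for the homogeneous complex \(k\)-Hessian equation,
\begin{equation}\label{eq:ext}
\begin{cases}
(dd^cu)^k\wedge\omega^{n-k}=0&\text{in }\C^n\setminus K,\\
u=-1&\text{on }K,\\
u\to0&\text{as }|z|\to\infty,
\end{cases}
\end{equation}
where \(\omega=dd^c|z|^2\). For \(K=\overline{B_r}\) the solution is \(\max(-1,-(r/|z|)^{2\beta})\). The total Hessian mass of the solution is the \(k\)-Hessian capacity of \(K\), which is defined for every compact set as follows. Write \(\Dc u=(u_{i\bar j})\) and \(S_k=\sigma_k/\binom nk\). For bounded \(k\)-subharmonic \(u\), let \(H_k(u)\) be the measure \((dd^cu)^k\wedge\omega^{n-k}\), normalized so that it equals \(S_k(\Dc u)\,dV\) when \(u\) is smooth. Set
\begin{gather*}
\Capa(K,\Omega)=\sup\{H_k(v)(K): v\text{ is \(k\)-subharmonic in }\Omega,\ -1\le v\le0\},\\
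\Capa(K)=\lim_{R\to\infty}\Capa(K,B_R).
\end{gather*}
With \(b_n=|B_1|=\pi^n/n!\), one has \(\Capa(\overline{B_r})=b_n\beta^kr^{2n-2k}\). Our main result says that no set of the same volume has smaller capacity.

\begin{theorem}\label{thm:main}
Let \(k\ge2\) and \(n\ge5k+2\). Every compact set \(K\subset\C^n\) satisfies
\[
\Capa(K)\ge\kappa\,|K|^{1-k/n},\qquad \kappa=\beta^kb_n^{k/n},
\]
and equality holds for balls.
\end{theorem}

For \(k=1\) this is the Poincar\'e--Faber--Szeg\H{o} inequality \cite{PS}. For real Hessian operators, symmetrization was developed by Tso \cite{Tso} and Trudinger \cite{Tr}, and Ma and Zhang \cite{MZ} used the exterior problem to derive geometric inequalities. In the complex case, Gao, Ma and Zhang solved \eqref{eq:ext} for a class of smooth pseudoconvex domains \cite{GMZext} and constructed the Green function with an interior pole \cite{GMZ}. Gao, Ma, Yu and Zhang \cite{GMYZ} then proved weighted \(C^{1,1}\) estimates for both problems.

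The comparison of capacity with volume is much less understood. For \(1<k<n\), Dinew and Ko\l{}odziej \cite{DK} proved that
\[
|K|\le C(\tau,\Omega)\Capa(K,\Omega)^\tau\qquad\text{for }\tau<\frac n{n-k}.
\]
This estimate underlies the \(L^\infty\) theory and the Sobolev inequalities for the operator; see \cite{AC,WZ}. The recent solution of B\l{}ocki's integrability conjecture by Pang, Sun, Wang and Zhou \cite{PSWZ} also concerns exponents below the critical one. Theorem~\ref{thm:main} gives the critical exponent together with the best constant.

The difficulty is that \(H_k\) is not invariant under real reflections when \(k\ge2\). Hence neither polarization nor moving planes can be used; compare \cite{Li}. For \(k=n\), Berman and Berndtsson \cite{BB} proved a symmetrization inequality for \(S^1\)-invariant functions on the ball, by methods specific to plurisubharmonic functions. For \(1<k<n\) we know of no earlier symmetrization theorem. We prove the following one.

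\begin{theorem}\label{thm:sym}
Let \(k\ge2\) and \(n\ge5k+2\). Let \(\Omega\subset\C^n\) be a bounded domain, and define \(R\) by \(\Capa(\overline{B_R})=\Capa(\overline\Omega)\). Let \(u\in C(\overline\Omega)\) be \(k\)-subharmonic and negative in \(\Omega\), with \(u=0\) on \(\partial\Omega\).
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a radial \(k\)-subharmonic function \(u^*\in C(\overline{B_R})\), vanishing on \(\partial B_R\), such that for all \(t<0\),
\[
H_k(u^*)(\{u^*<t\})=H_k(u)(\{u<t\}),\qquad |\{u<t\}|\le|\{u^*<t\}|.
\]
\item Suppose that \(H_k(u)\le f\,dV\) with \(f\in L^1(\Omega)\), and let \(f^\#\) be the symmetric decreasing rearrangement of \(f\). Then
\[
u^*(z)\ge-\int_{|z|^2}^{R^2}\Bigl(\frac1{b_ns^n}\int_{B_{\sqrt s}}f^\#\,dV\Bigr)^{1/k}ds .
\]
\end{enumerate}
\end{theorem}

By (a), \(u\) and \(u^*\) have the same energy \(E(u)=\int(-u)H_k(u)\), while every \(L^q\) norm of \(u^*\) is at least that of \(u\). So scale invariant Hessian Sobolev inequalities reduce, with their best constants, to radial functions. Part (b) is the analogue of Talenti's theorem \cite{Ta}: the right-hand side is the radial solution of \(H_k(v)=f^\#dV\) in \(B_R\). It gives an \(L^\infty\) estimate which is attained for radial decreasing data on balls.

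We prove Theorem~\ref{thm:main} through the nondegenerate approximating equation
\begin{equation}\label{eq:approx}
S_k(I+\Dc u)=F(u)\quad\text{in }\C^n .
\end{equation}
Let \(\Gamma_k\) be the open G\aa rding cone of Hermitian matrices. We call \(u\) \emph{admissible} if \(I+\Dc u\in\Gamma_k\). Then
\[
T^{i\bar j}=T_u^{i\bar j}=S_k^{i\bar j}(I+\Dc u)
\]
is positive definite and divergence free, where \(S_k^{i\bar j}\) denotes the first derivatives of \(S_k\). The second variation associated with \eqref{eq:approx} is
\[
Q(h)=\int\bigl(T^{i\bar j}h_ih_{\bar j}+F'(u)h^2\bigr)dV .
\]
Below, \(Du\) and \(D^2u\) are the real gradient and Hessian. The key step is the following symmetry theorem.

\begin{theorem}\label{thm:radial}
Let \(k\ge2\), \(n\ge5k+2\), and let \(F\) be smooth and positive. Let \(u\) be a smooth admissible solution of \eqref{eq:approx} such that \(u,Du,D^2u\) are bounded and \(Du\in L^2(\C^n)\). Suppose that there are a nonnegative \(\rho\in C_c(\C^n)\) and a constant \(C\) with
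\begin{equation}\label{eq:stable}
Q(h)+C\Bigl(\int\rho h\,dV\Bigr)^2\ge0\qquad\text{for all real }h\in C_c^\infty(\C^n).
\end{equation}
Then \(u\) is radially symmetric about some point.
\end{theorem}

As in \cite{GMYZ}, we start from the solutions of the linearized equation produced by symmetries, here the components of \(Du\). We keep the length of \(Du\) but turn it into the radial direction, and test \eqref{eq:stable} with \(|Du|\,z/|z|\). One divergence identity then shows that the second variation is negative unless \(u\) is radial. The identity works because \(T\) commutes with \(\Dc u\).

Choosing the origin so that the test functions satisfy the constraint is the classical device of Hersch \cite{He}. Related uses of the second variation to prove roundness are found in \cite{BdC,EI,FL,Ka}. Test functions containing the factor \(|Du|\) appear in \cite{SZ}, and the comparison of a unit vector field with \(z/|z|\) is reminiscent of \cite{Lin}.

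Our results leave two questions open. The hypothesis \(n\ge5k+2\) enters only through Lemma~\ref{lem:alg}; we expect Theorem~\ref{thm:main} to hold for all \(k<n\), but we do not prove this. We also do not show that balls are the only sets for which equality holds.

Section~\ref{sec:radial} proves Theorem~\ref{thm:radial}. In Section~\ref{sec:torus} we solve a variational problem on large flat tori and apply Theorem~\ref{thm:radial} to the limits of its minimizers. Section~\ref{sec:cap} deduces Theorem~\ref{thm:main}. Section~\ref{sec:sym} proves Theorem~\ref{thm:sym} and treats the Green function.

\section{Radial Symmetry for the Approximating Equation}\label{sec:radial}

From now on \(k\ge2\) and \(n\ge5k+2\). We write \(\ip vw=\sum v_j\bar w_j\). We use the following consequences of G\aa rding's theory \cite{Ga}. The function \(\log S_k\) is concave on \(\Gamma_k\), and for \(A,M\in\Gamma_k\),
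\begin{equation}\label{eq:garding}
S_k^{i\bar j}(A)M_{i\bar j}>0,\qquad \det\bigl(S_k^{i\bar j}(A)\bigr)\ge c_{n,k}\,S_k(A)^{n(k-1)/k}.
\end{equation}
We begin with a lemma from linear algebra.

\begin{lemma}\label{lem:alg}
Let \(\nu,\xi\in\C^n\) be unit vectors. Write \(\gamma=\ip\xi\nu=c+\sqrt{-1}\,d\) and \(p=1-|\gamma|^2\). For \(\zeta\in\C^n\) put \(x=\ip\zeta\nu\) and \(\eta=\ip\zeta{\xi-\gamma\nu}\). The Hermitian form
\[
\mathcal M(\zeta)=(p+d^2)|\zeta|^2-\Bigl(\frac72p+3d^2\Bigr)|x|^2-\frac72|\eta|^2+5d\,\Im(\eta\bar x)
\]
vanishes if \(\nu=\pm\xi\), and belongs to \(\Gamma_k\) otherwise.
\end{lemma}

\begin{proof}
Since \(p+d^2=1-c^2\), the first assertion is clear. Suppose \(c^2<1\), and set \(\tau=d^2/(1-c^2)\in[0,1]\). The vector \(\xi-\gamma\nu\) is orthogonal to \(\nu\) and has length \(\sqrt p\). Hence \(\mathcal M=(1-c^2)(I-B)\), where \(B\) has a single nonzero \(2\times2\) block in a suitable unitary basis. The diagonal entries of this block are \(\frac72(1-\tau)+3\tau\) and \(\frac72(1-\tau)\), and its off-diagonal entries have modulus \(\frac52\sqrt{\tau(1-\tau)}\). Thus
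\[
\tr B=7-4\tau,\qquad \sigma_2(B)=\frac{49}4-\frac{81}4\tau+8\tau^2\ge12-20\tau .
\]
For \(1\le j\le k\) we get
\begin{align*}
S_j(I-B)&=1-\frac jn\tr B+\frac{j(j-1)}{n(n-1)}\sigma_2(B)\\
&\ge\frac{(n-1)(n-7j)+12j(j-1)}{n(n-1)}+\frac{4j\tau}n\Bigl(1-\frac{5(j-1)}{n-1}\Bigr).
\end{align*}
The last term is nonnegative. Write \(n=5j+2+\ell\) with \(\ell\ge0\). Then the numerator of the first term is \(2(j-1)^2+3(j+1)\ell+\ell^2\). It is positive, because \(\ell\ge5\) when \(j=1\).
\end{proof}

Let \(u\) be smooth and admissible. For a \(\C^n\)-valued function \(V\), put
\[
|\nabla V|_T^2=T^{i\bar j}\bigl(\ip{\partial_iV}{\partial_jV}+\ip{\partial_{\bar j}V}{\partial_{\bar i}V}\bigr).
\]
This is twice the sum of \(T^{i\bar j}h_ih_{\bar j}\) over the \(2n\) real components \(h\) of \(V\). Define
\begin{gather*}
G=(u_{\bar1},\dots,u_{\bar n}),\qquad g=|G|,\qquad \nu=G/g,\qquad \hat z=z/|z|,\qquad c=\Re\ip{\hat z}\nu,\\
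Z=\frac{2g^2}{|z|}(\hat z-c\nu)=\frac2{|z|^2}\bigl(|G|^2z-\Re\ip zG\,G\bigr).
\end{gather*}
The vector \(G\) is one half of the real gradient, and \(Z\) is smooth away from the origin.

\begin{proposition}\label{prop:point}
At every point where \(z\ne0\) and \(g\ne0\),
\begin{equation}\label{eq:point}
g^2\bigl(|\nabla\nu|_T^2-|\nabla\hat z|_T^2\bigr)+\Re\,\partial_i\bigl(T^{i\bar j}Z_j\bigr)\ge0,
\end{equation}
and the inequality is strict unless \(\nu=\pm\hat z\).
\end{proposition}

\begin{proof}
After a unitary change of coordinates, \(\Dc u\) is diagonal at the given point. Then \(T=\operatorname{diag}(t_1,\dots,t_n)\) there. Fix \(j\), let \(\zeta\) be the \(j\)-th coordinate vector, and put \(X=|z|\partial_j\) and \(\bar X=|z|\partial_{\bar j}\). Since \(T\) is divergence free, the left side of \eqref{eq:point} equals \(g^2|z|^{-2}\sum_jt_jI_j\), where
\[
I_j=|X\nu|^2+|\bar X\nu|^2-|X\hat z|^2-|\bar X\hat z|^2+|z|g^{-2}\Re\ip{XZ}\zeta .
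\]
We use the notation of Lemma~\ref{lem:alg} with \(\xi=\hat z\). We also set
\[
y=\ip\zeta{\hat z}=\eta+\bar\gamma x,\qquad \theta=\ip{X\nu}\nu,\qquad P=\Re(\eta\bar x).
\]
Because \(\Dc u\) is diagonal, \(XG=\lambda g\zeta\) with the real number \(\lambda=|z|u_{j\bar j}/g\). Together with \(|\nu|=1\), this gives
\[
Xg=(\lambda x-\theta)g,\qquad X\nu=\lambda(\zeta-x\nu)+\theta\nu,\qquad \bar X\nu=q-\bar\theta\nu,
\]
for some vector \(q\perp\nu\). Moreover,
\[
X|z|=\frac y2|z|,\qquad X\hat z=\zeta-\frac y2\hat z,\qquad \bar X\hat z=-\frac{\bar y}2\hat z .
\]
It follows that
\begin{gather*}
|X\nu|^2+|\bar X\nu|^2=\lambda^2(1-|x|^2)+|q|^2+2|\theta|^2,\qquad |X\hat z|^2+|\bar X\hat z|^2=1-\tfrac12|y|^2,\\
2Xc=X\ip{\hat z}\nu+X\ip\nu{\hat z}=x-cy+\lambda\eta+\ip{\hat z}q+\theta(\bar\gamma-\gamma),
\end{gather*}
and
\[
|z|g^{-2}\ip{XZ}\zeta=(\bar y-c\bar x)(4\lambda x-4\theta-y)+2-|y|^2-2\bar x\,Xc-2c\bigl(\lambda(1-|x|^2)+\theta\bar x\bigr).
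\]
Note that \(\Re\bigl((\bar y-c\bar x)x\bigr)=P\). Collecting the terms in \(\lambda\), \(q\) and \(\theta\), we find
\begin{align*}
I_j={}&\Bigl[(\lambda^2-2c\lambda)(1-|x|^2)+3\lambda P\Bigr]+\Bigl[|q|^2-\Re\bigl(\bar x\ip{\hat z}q\bigr)\Bigr]\\
&+\Bigl[2|\theta|^2-2\Re\bigl(\theta(2\bar y-\gamma\bar x)\bigr)\Bigr]+1-\frac32|y|^2-|x|^2+2c\Re(y\bar x).
\end{align*}
We have \(P^2\le p|x|^2(1-|x|^2)\) and \(|\ip{\hat z}q|^2\le p|q|^2\). Completing squares, the three brackets are bounded below respectively by
\[
3cP-c^2(1-|x|^2)-\frac94p|x|^2,\qquad -\frac14p|x|^2,\qquad -\frac12|2y-\bar\gamma x|^2 .
\]
Substituting \(y=\eta+\bar\gamma x\) yields
\[
I_j\ge1-c^2+\Bigl(3c^2-1-2|\gamma|^2-\frac52p\Bigr)|x|^2-\frac72|\eta|^2+5cP-5\Re(\gamma\eta\bar x).
\]
Since \(c^2=1-p-d^2\) and \(|\gamma|^2=1-p\), the right side is exactly \(\mathcal M(\zeta)\). The form \(\mathcal M\) does not depend on \(j\). The proposition therefore follows from Lemma~\ref{lem:alg} and the first inequality in \eqref{eq:garding}.
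\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
The matrices \(I+\Dc u\) stay in a compact subset of \(\Gamma_k\), so \(T\) is bounded and uniformly elliptic. Thus \eqref{eq:stable} extends to all \(h\in H^1(\C^n)\). For vector-valued functions we let \(Q\) denote the sum over real components.

Differentiating \eqref{eq:approx} gives \(T^{i\bar j}G_{i\bar j}=F'(u)G\), an equation in divergence form. Since \(G\in L^2\), Caccioppoli's inequality gives \(G\in H^1\), and then \(Q(G)=0\). As \(g\) is bounded and \(n\ge2\), we also have \(g/|z|\in L^2\). Hence \(g\hat z\in H^1\) and \(Z\in W^{1,1}\), for any choice of origin.

Place the origin at a minimum point of the \(C^1\) convex function \(a\mapsto\int\rho g|z-a|\,dV\). Then \(\int\rho g\hat z\,dV=0\), so \eqref{eq:stable} gives \(Q(g\hat z)\ge0\). For a unit vector field \(e\) one has \(|\nabla(ge)|_T^2=|\nabla g|_T^2+g^2|\nabla e|_T^2\). Also \(\nabla G\), \(\nabla g\) and \(\nabla Z\) vanish almost everywhere on \(\{g=0\}\). Therefore
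\[
\int_{\{g>0\}}g^2\bigl(|\nabla\nu|_T^2-|\nabla\hat z|_T^2\bigr)dV=2Q(G)-2Q(g\hat z)\le0 .
\]
The divergence term in \eqref{eq:point} has integral zero, because \(Z\in W^{1,1}\) and \(T\) is bounded and divergence free. Proposition~\ref{prop:point} now forces \(\nu=\pm\hat z\) wherever \(z\neq0\) and \(g\ne0\). So \(Du\) is everywhere a real multiple of \(z\), and \(u\) is radial.
\end{proof}

\section{The Variational Problem on Flat Tori}\label{sec:torus}

In this section we write \(S(u)=S_k(I+\Dc u)\). If \(u\) is admissible, so is \(tu\) for \(0\le t\le1\). Define
\[
\mathcal I(u)=\int\Bigl[\int_0^1(1-t)\,T_{tu}^{i\bar j}u_iu_{\bar j}\,dt+e^u-1-u\Bigr]dV .
\]
The integrand is nonnegative. Our aim is the following form of the isocapacitary inequality.

\begin{proposition}\label{prop:shift}
Every admissible \(\phi\in C_c^\infty(\C^n)\) satisfies
\[
(k+1)\,\mathcal I(\phi)\ge\kappa\,|\{\phi\le-1\}|^{1-k/n}.
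\]
\end{proposition}

Fix \(\phi\), and put \(m_0=|\{\phi\le-1\}|\) and \(N=2+\sup|\phi|\). Fix also \(0<\delta<1\) and \(A>0\). Let \(\Psi\) be smooth and nonincreasing, with \(\Psi=1\) on \((-\infty,-1]\) and \(\Psi=0\) on \([-1+\delta,\infty)\). Set
\[
\psi=-\Psi',\qquad \Lambda(m)=A(m_0-m)_+^3,\qquad F_\mu(t)=e^t+\mu\psi(t).
\]
For \(m\ge0\) we have \(0\le-\Lambda'(m)\le\mu_0:=3Am_0^2\) and \(0\le\Lambda''(m)\le6Am_0\).

For large \(L\), regard \(\phi\) as a function on the torus \(X_L=\C^n/L(\mathbb Z+\sqrt{-1}\,\mathbb Z)^n\). Let \(\mathcal H\) be the set of smooth admissible functions on \(X_L\) with \(|u|\le N\). We minimize
\[
\mathcal F(u)=\mathcal I(u)+\Lambda(m(u)),\qquad m(u)=\int_{X_L}\Psi(u)\,dV,
\]
over \(\mathcal H\). Note that \(\mathcal F(\phi)=\mathcal I(\phi)\). The constants below may depend on \(n,k,\phi,\Psi,A\), but never on \(L\).

Put \(\mathcal J(u)=-\int_0^1\int_{X_L}uS(tu)\,dV\,dt\). Because \(T\) is divergence free,
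\begin{equation}\label{eq:var}
\frac d{dt}\mathcal J(u+th)=-\int hS(u+th)\,dV,\qquad
\frac{d^2}{dt^2}\mathcal J(u+th)=\int T_{u+th}^{i\bar j}h_ih_{\bar j}\,dV .
\end{equation}
So \(\mathcal J\) is convex on \(\mathcal H\), and Taylor's formula gives \(\mathcal I(u)=\mathcal J(u)+\int(e^u-1)\,dV\).

Choose \(M\ge1\) such that \(|(\log F_\mu)'|\le M\) for all \(\mu\in[0,\mu_0]\). Then \(\Theta_\mu(t)=Mt-\log F_\mu(t)\) is nondecreasing, and \(\Theta_\mu(\pm N)=\pm(M-1)N\). The next lemma lowers \(\mathcal F\) and improves the real Hessian bound at the same time.

\begin{lemma}\label{lem:descent}
For each \(u\in\mathcal H\) there are \(\mu\in[0,\mu_0]\) and \(v\in\mathcal H\) such that
\begin{equation}\label{eq:step}
\log S(v)=Mv-\Theta_\mu(u),
\end{equation}
and
\[
|v|\le(1-1/M)N,\qquad \mathcal F(v)\le\mathcal F(u),\qquad
\|D^2v\|_\infty\le C\bigl(1+\|D^2u\|_\infty\bigr)^{1-\frac1{2n}} .
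\]
\end{lemma}

\begin{proof}
\emph{Existence.} For smooth \(f\), consider \(\log S(v)=Mv+f\) on \(X_L\), and let \(\mathcal L=T_v^{i\bar j}\partial_i\partial_{\bar j}/S(v)\). The maximum principle gives \(\min(-f)\le Mv\le\max(-f)\). For a real unit vector \(\xi\), concavity gives
\begin{equation}\label{eq:vxx}
\mathcal Lv_{\xi\xi}\ge Mv_{\xi\xi}+f_{\xi\xi}.
\end{equation}
Hence \(v_{\xi\xi}\le\|D^2f\|_\infty/M\). Since \(\Delta v>-4n\), this bounds \(D^2v\), and the equation is uniformly elliptic. The Evans--Krylov theorem and the continuity method \cite{GT} give a smooth admissible solution. By the maximum principle it is unique and depends continuously on \(f\) in the uniform norm.

Thus \eqref{eq:step} has a solution \(v_\mu\) for each \(\mu\), and \(|v_\mu|\le(1-1/M)N\). By the intermediate value theorem we can choose \(\mu\in[0,\mu_0]\) with \(\mu=-\Lambda'(m(v_\mu))\). Put \(v=v_\mu\).

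\emph{Descent.} Equation \eqref{eq:step} reads \(S(v)=F_\mu(u)e^{M(v-u)}\). By the convexity of \(\mathcal J\) and \(\Lambda\),
\begin{align*}
\mathcal F(v)-\mathcal F(u)&\le\int\bigl[-(v-u)S(v)+e^v-e^u-\mu(\Psi(v)-\Psi(u))\bigr]dV\\
&=\int\int_u^v\bigl[F_\mu(t)-F_\mu(u)e^{M(v-u)}\bigr]dt\,dV .
\end{align*}
The inner integral is nonpositive for either sign of \(v-u\), since \(\log F_\mu\) is \(M\)-Lipschitz.

\emph{The Hessian bound.} Lift all functions to \(\C^n\). Suppose that \(a=\max v_{\xi\xi}=v_{\xi\xi}(z_0)\) is positive. The function \(w=v+N+|z-z_0|^2\) satisfies \(\mathcal Lw=k\), \(w\ge|z-z_0|^2\) and \(w(z_0)\le2N\). Put
\[
\varepsilon=\frac1{8N+2k},\qquad r^2=\frac1{2\varepsilon},\qquad h=v_{\xi\xi}-\frac a2-\varepsilon aw .
\]
Then \(h(z_0)\ge a/4\), and \(h\le0\) on \(\partial B_r(z_0)\). On \(\{h>0\}\) we have \(Mv_{\xi\xi}\ge a/2\ge\varepsilon ak\), so \eqref{eq:vxx} gives
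\[
\mathcal Lh\ge-C\bigl(|D^2u|+|Du|^2\bigr).
\]
Since \(S(v)\le C\), \eqref{eq:garding} bounds the determinant of the coefficients of \(\mathcal L\) from below. We apply the Aleksandrov maximum principle \cite[Theorem 9.1]{GT}, and then the Gagliardo--Nirenberg and Calder\'on--Zygmund inequalities with \(|u|\le N\). This gives
\[
a\le C\bigl\||D^2u|+|Du|^2\bigr\|_{L^{2n}(B_r(z_0))}\le C\bigl(1+\|\Delta u\|_{L^{2n}(B_{2r}(z_0))}\bigr).
\]
Finally, \(\Delta u>-4n\) and \(|u|\le N\) imply \(\|\Delta u\|_{L^1(B_{2r}(z_0))}\le C\). Interpolating between \(L^1\) and \(L^\infty\) gives the required bound for \(a\). The lower bound for \(D^2v\) follows from \(\Delta v>-4n\).
\end{proof}

\begin{lemma}\label{lem:min}
The functional \(\mathcal F\) has a minimizer \(u_L\in\mathcal H\). It solves \(S(u_L)=F_{\mu_L}(u_L)\) for some \(\mu_L\in[0,\mu_0]\), and each of its derivatives is bounded independently of \(L\). For all real \(h\in C^\infty(X_L)\),
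\begin{equation}\label{eq:stableL}
\int_{X_L}\bigl(T_{u_L}^{i\bar j}h_ih_{\bar j}+F_{\mu_L}'(u_L)h^2\bigr)dV+6Am_0\Bigl(\int_{X_L}\psi(u_L)h\,dV\Bigr)^2\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Start from any element of \(\mathcal H\) and iterate Lemma~\ref{lem:descent}. Since \(1-\frac1{2n}<1\), all sufficiently late iterates have real Hessian bounded by a constant that depends neither on the starting point nor on \(L\). For these iterates \eqref{eq:step} is uniformly elliptic, and its right side is bounded in \(C^2\). The Evans--Krylov theorem then gives a uniform \(C^{2,\alpha}\) bound on unit balls.

We may therefore choose a minimizing sequence that converges in \(C^2\) to an admissible \(u_L\in C^{2,\alpha}\) with \(|u_L|<N\). For smooth \(h\) and small \(|t|\), the function \(u_L+th\) is a \(C^2\) limit of elements of \(\mathcal H\). So \(\mathcal F(u_L+th)\ge\mathcal F(u_L)\). By \eqref{eq:var}, the first variation gives the equation with \(\mu_L=-\Lambda'(m(u_L))\). Schauder estimates give the bounds on all derivatives, and the second variation gives \eqref{eq:stableL}.
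\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
We have
\begin{equation}\label{eq:upper}
\mathcal I(u_L)+\Lambda(m(u_L))\le\mathcal I(\phi).
\end{equation}
By uniform ellipticity, the integrand of \(\mathcal I(u_L)\) is at least \(C^{-1}(|Du_L|^2+u_L^2)\). Together with the uniform Lipschitz bound, this shows that \(\{u_L\le-1+\delta\}\) is covered by a bounded number of balls of radius \(2\).

Pass to a sequence \(L\to\infty\), and merge balls whose centers stay a bounded distance apart. We obtain points \(p_{1,L},\dots,p_{J,L}\), with mutual distances tending to infinity, such that balls of a fixed radius about them cover \(\{u_L\le-1+\delta\}\). We may assume that \(\mu_L\to\mu\), that \(m(u_L)\to m\), and that \(u_L(p_{i,L}+\cdot)\to u^i\) in \(C^\infty_{\rm loc}(\C^n)\). Then
\begin{equation}\label{eq:split}
\sum_i\mathcal I(u^i)\le\liminf\mathcal I(u_L),\qquad m\le\sum_i|\{u^i<-1+\delta\}| .
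\end{equation}
Each \(u^i\) is Lipschitz and lies in \(H^1(\C^n)\), so it tends to zero at infinity. It satisfies the hypotheses of Theorem~\ref{thm:radial} with \(F=F_\mu\) and \(\rho=\psi(u^i)\), because \eqref{eq:stableL} passes to the limit for compactly supported \(h\). Hence \(u^i\) is radial.

After a translation, write \(u^i=f(s)\) with \(s=|z|^2\). Suppose that \(\{u^i<-1+\delta\}\) is nonempty, and let \(s_0=\sup\{s:f(s)<-1+\delta\}\). The eigenvalues of \(I+t\Dc u^i\) in the directions orthogonal to \(z\) equal \(1+tf'\). So, where \(f'>0\),
\[
T_{tu^i}^{j\bar l}u^i_ju^i_{\bar l}=\frac kn(1+tf')^{k-1}sf'^2\ge\frac kn\,t^{k-1}sf'^{\,k+1}.
\]
Since \(dV=nb_ns^{n-1}ds\) on radial functions, we obtain
\[
(k+1)\,\mathcal I(u^i)\ge b_n\int_{s_0}^\infty s^n(f')_+^{k+1}ds .
\]
On the other hand, H\"older's inequality gives
\[
(1-\delta)^{k+1}\le\Bigl(\int_{s_0}^\infty(f')_+\,ds\Bigr)^{k+1}\le\beta^{-k}s_0^{k-n}\int_{s_0}^\infty s^n(f')_+^{k+1}ds .
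\]
As \(|\{u^i<-1+\delta\}|\le b_ns_0^n\), it follows that
\[
(k+1)\,\mathcal I(u^i)\ge(1-\delta)^{k+1}\kappa\,|\{u^i<-1+\delta\}|^{1-k/n}.
\]
Sum over \(i\), and use \eqref{eq:upper}, \eqref{eq:split} and the subadditivity of \(m\mapsto m^{1-k/n}\). This gives
\[
(k+1)\,\mathcal I(\phi)\ge(1-\delta)^{k+1}\kappa\,m^{1-k/n},\qquad A(m_0-m)_+^3\le\mathcal I(\phi).
\]
Letting \(A\to\infty\) and then \(\delta\to0\) finishes the proof.
\end{proof}

\section{The Isocapacitary Inequality for the Complex Hessian Equation}\label{sec:cap}

We recall some standard facts from the potential theory of \(k\)-subharmonic functions \cite{Bl,SA,Lu}. Let \(B\) be a ball. Let \(\mathcal E_0(B)\) be the class of bounded \(k\)-subharmonic functions on \(B\) with boundary limit zero and finite Hessian mass.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item If \(K\subset B\) is compact, \(W\in\mathcal E_0(B)\) and \(W\le-1\) on \(K\), then \(\Capa(K,B)\le E(W)\). The relative extremal function \(V\) of the closed \(\varepsilon\)-neighborhood of \(K\) is continuous and belongs to \(\mathcal E_0(B)\). It equals \(-1\) near \(K\), and \(E(V)\to\Capa(K,B)\) as \(\varepsilon\to0\).
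\item For \(V,W\in\mathcal E_0(B)\), one has \(E(W)-E(V)\le(k+1)\int(V-W)H_k(W)\).
\item If \(f\le0\) is continuous and lies above an element of \(\mathcal E_0(B)\), then its largest \(k\)-subharmonic minorant \(W\) belongs to \(\mathcal E_0(B)\), and \(H_k(W)\) is carried by \(\{W=f\}\).
\item If \(W\le f\) are bounded and \(k\)-subharmonic in an open set, then \(H_k(W)\le H_k(f)\) on \(\{W=f\}\).
\end{enumerate}
We also use two further facts. The measures \(H_k(u)\) and \(uH_k(u)\) converge weakly along decreasing sequences with bounded limit. Bounded \(k\)-subharmonic functions that agree outside a compact subset of an open set have the same total Hessian mass there.

We first remove the shift from Proposition~\ref{prop:shift}.

\begin{lemma}\label{lem:entire}
Let \(\varphi\) be smooth and \(k\)-subharmonic on \(\C^n\), with \(|D^l\varphi|\le C(1+|z|)^{-2\beta-l}\) for \(l=0,1,2\). Then \(E(\varphi)\ge\kappa\,|\{\varphi\le-1\}|^{1-k/n}\).
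\end{lemma}

\begin{proof}
Let \(\chi\in C_c^\infty(B_2)\) equal \(1\) on \(B_1\), and put \(\varphi_r=\chi(z/r)\varphi\) for large \(r\). If \(\varepsilon=C_1r^{-2\beta-2}\) with \(C_1\) large, then \(\varepsilon I+\Dc\varphi_r\in\Gamma_k\) everywhere. Apply Proposition~\ref{prop:shift} to \(\varphi_r(z/\sqrt\varepsilon)\), and divide by \(\varepsilon^{n-k}\). We get
\begin{multline*}
\frac\kappa{k+1}|\{\varphi\le-1\}|^{1-k/n}\le\int\int_0^1(1-t)S_k^{i\bar j}(\varepsilon I+t\Dc\varphi_r)(\varphi_r)_i(\varphi_r)_{\bar j}\,dt\,dV\\
+C\varepsilon^k\int\varphi_r^2\,dV .
\end{multline*}
Since \(k(2\beta+2)=2n\), we have \(\varepsilon^k=Cr^{-2n}\), and the last term tends to zero as \(r\to\infty\). The first integrand is bounded by \(C(1+|z|)^{-2n-2\beta}\). By dominated convergence and an integration by parts, the right side tends to
\[
\frac1{k(k+1)}\int S_k^{i\bar j}(\Dc\varphi)\varphi_i\varphi_{\bar j}\,dV=\frac{E(\varphi)}{k+1}.\qedhere
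\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(K\subset B_r\), let \(R\) be large, and put
\[
\Phi=-(r/|z|)^{2\beta},\qquad \delta=3(r/R)^{2\beta}<1 .
\]
Let \(V\) be the extremal function in \(B_R\) of a small closed neighborhood of \(K\) contained in \(B_r\). Since \(\max(\Phi,-1)\) is a competitor, \(V\ge\Phi\). Define
\[
\varphi=\max(V-\delta,2\Phi)\ \text{ in }B_R,\qquad \varphi=2\Phi\ \text{ outside }B_R .
\]
Near \(\partial B_R\) we have \(2\Phi>-\delta\). So \(\varphi\) is continuous and \(k\)-subharmonic on \(\C^n\), with total Hessian mass \(2^k\Capa(\overline{B_r})\). On the ball \(\{\Phi<-\delta\}\), which contains \(K\), we have \(\varphi=V-\delta\). Elsewhere \(\varphi\ge-2\delta\). Therefore
\[
E(\varphi)\le E(V)+2^{k+1}\delta\,\Capa(\overline{B_r}).
\]
The standard regularizations \(\varphi_j\) of \(\varphi\) satisfy the hypotheses of Lemma~\ref{lem:entire}, and \(\varphi_j\le-1\) on \(K\) for large \(j\). They decrease to \(\varphi\) and satisfy uniform decay bounds outside \(B_{2R}\), so \(E(\varphi_j)\to E(\varphi)\). Shrinking the neighborhood of \(K\) and using (P1), we obtain
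\[
\kappa|K|^{1-k/n}\le\Capa(K,B_R)+2^{k+1}\delta\,\Capa(\overline{B_r}).
\]
Now let \(R\to\infty\). Equality for balls follows from the formula for \(\Capa(\overline{B_r})\).
\end{proof}

\section{Symmetrization and the Green Function}\label{sec:sym}

Let \(u\) and \(\Omega\) be as in Theorem~\ref{thm:sym}. For \(t<0\) put
\[
K_t=\{u\le t\},\qquad \mathsf M(t)=H_k(u)(\{u<t\}).
\]
The function \(\mathsf M\) is finite, nondecreasing and left continuous. The following lemma is a Hessian version of the classical inequality for conductors connected in series; compare \cite{Maz}.

\begin{lemma}\label{lem:series}
If \(\min u<a<b<0\), then \(\mathsf M(b)>0\) and
\[
\Capa(K_a)^{-1/k}\ge\Capa(K_b)^{-1/k}+(b-a)\,\mathsf M(b)^{-1/k}.
\]
\end{lemma}

\begin{proof}
Let \(B\supset\overline\Omega\) be a ball, and let \(V\) be as in (P1) for \(K_b\). Put \(h=\max(u,a)-b\) on \(\{u<b\}\), and \(h=0\) elsewhere in \(B\). Then \(h\) is continuous and \((b-a)V\le h\le0\). For \(s\ge0\), let \(W_s\) be the largest \(k\)-subharmonic minorant of \(V+sh\).

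On the open set \(\{u<b\}\), the function \(V+sh=-1+sh\) is \(k\)-subharmonic, with Hessian mass \(s^k\mathsf M(b)\). By (P3) and (P4), \(H_k(W_s)(\{u<b\})\le s^k\mathsf M(b)\). For \(0\le s'<s\), (P2) and (P3) give
\[
E(W_s)-E(W_{s'})\le(k+1)(s-s')\int(-h)H_k(W_s)\le(k+1)(s-s')s^k(b-a)\mathsf M(b).
\]
Summing over finer and finer partitions of \([0,s]\), we get \(E(W_s)\le E(V)+s^{k+1}(b-a)\mathsf M(b)\). Moreover, \(W_s\le-1-s(b-a)\) on \(K_a\). Use (P1), and let the radius of \(B\) tend to infinity. Then
\[
\bigl(1+s(b-a)\bigr)^{k+1}\Capa(K_a)\le\Capa(K_b)+s^{k+1}(b-a)\mathsf M(b)\qquad\text{for all }s\ge0 .
\]
Since \(K_a\) contains a ball, letting \(s\to\infty\) shows that \(\mathsf M(b)>0\). The choice \(s=(\Capa(K_b)/\mathsf M(b))^{1/k}\) gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Sum Lemma~\ref{lem:series} over partitions of \([t,b]\), and let \(b\uparrow0\). For \(\min u<t<0\) this gives
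\[
\Capa(K_t)^{-1/k}\ge\Capa(\overline{B_R})^{-1/k}+\int_t^0\mathsf M^{-1/k}.
\]
Define \(s(t)\) by
\begin{equation}\label{eq:s}
s(t)^{-\beta}=R^{-2\beta}+\beta b_n^{1/k}\int_t^0\mathsf M^{-1/k}.
\end{equation}
The previous inequality says that \(\Capa(K_t)\) is at most the capacity of the ball of radius \(\sqrt{s(t)}\). By Theorem~\ref{thm:main},
\begin{equation}\label{eq:vol}
|K_t|\le b_ns(t)^n .
\end{equation}

The function \(s(t)\) increases continuously and strictly, from some \(s_0\ge0\) to \(R^2\). Let \(\varphi\) be its inverse, extended by \(\min u\) on \([0,s_0]\), and put \(u^*(z)=\varphi(|z|^2)\). By \eqref{eq:s}, \(-s(t)^{-\beta}\) is concave in \(t\). So \(u^*\) is a convex nondecreasing function of \(-|z|^{-2\beta}\), and hence is \(k\)-subharmonic. For \(s=s(t)\), the radial formula for the Hessian mass and \eqref{eq:s} give
\[
H_k(u^*)(B_{\sqrt s})=b_ns^n\varphi'(s-)^k=\mathsf M(t).
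\]
Since \(\{u^*<t\}=B_{\sqrt s}\), this and \eqref{eq:vol} prove (a).

Under the hypothesis of (b), \eqref{eq:vol} and the Hardy--Littlewood inequality give
\[
b_ns^n\varphi'(s-)^k=\mathsf M(t)\le\int_{\{u<t\}}f\,dV\le\int_{B_{\sqrt s}}f^\#dV\qquad\text{for }s_0<s<R^2 .
\]
For \(s<s_0\) we have \(\varphi'=0\). Integrating from \(|z|^2\) to \(R^2\) proves (b).
\end{proof}

We end with the Green function studied in \cite{GMZ,GMYZ}. Let \(0\in\Omega\), and let \(u\in C(\overline\Omega\setminus\{0\})\) be \(k\)-subharmonic, with
\[
H_k(u)=0\ \text{ in }\Omega\setminus\{0\},\qquad u=-1\ \text{ on }\partial\Omega,\qquad u=-|z|^{-2\beta}+O(1)\ \text{ as }z\to0 .
\]

\begin{proposition}
Let \(k\ge2\), \(n\ge5k+2\), and \(\Capa(\overline{B_R})=\Capa(\overline\Omega)\). For every \(t>0\),
\[
|\{u<-1-t\}|\le b_n\bigl(R^{-2\beta}+t\bigr)^{-n/\beta},
\]
with equality when \(\Omega=B_R\).
\end{proposition}

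\begin{proof}
The total Hessian mass \(\mathsf M_0\) of \(\max(u+1,-j)\) does not depend on \(j>0\). For \(\varepsilon>0\) and \(C\) large, the function \(\max(u-C,-(1+\varepsilon)|z|^{-2\beta})\) equals \(u-C\) near the origin and \(-(1+\varepsilon)|z|^{-2\beta}\) near \(\partial\Omega\). Truncating it far below and comparing masses gives \(\mathsf M_0\le(1+\varepsilon)^kb_n\beta^k\). Hence \(\mathsf M_0\le b_n\beta^k\).

Apply \eqref{eq:s} and \eqref{eq:vol} to \(\max(u+1,-j)\) with \(j>t\). We obtain \(s(-t)^{-\beta}\ge R^{-2\beta}+t\), which is the stated bound. For \(\Omega=B_R\) one has \(u+1=R^{-2\beta}-|z|^{-2\beta}\), so equality holds.
\end{proof}

\end{document}
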